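\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\II{\mathrm{II}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Fourier frames for closed submanifolds]{Fourier frames for closed submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a point of a submanifold of $\R^d$ curved if the second fundamental form there is nondegenerate in every normal direction. We prove that one curved point on a closed $C^2$ submanifold, of any dimension and codimension, prevents its surface measure from having a Fourier frame. This extends a theorem of Iosevich, Lai, Liu and Wyman on boundaries of convex bodies. We also prove the converse for generic closed smooth submanifolds: if no point is curved, there are Fourier frames that are arbitrarily close to tight.

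Consequently, a generic closed $k$-dimensional submanifold has a Fourier frame exactly when the codimension exceeds $\rho(k/2)+1$, where $\rho$ is the Radon--Hurwitz function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A finite positive measure $\mu$ on $\R^d$ admits a \emph{Fourier frame}, or is \emph{frame-spectral}, if there are a countable set $\Lambda\subset\R^d$ and constants $0<A\le B<\infty$ such that the counting measure $\nu$ of $\Lambda$ satisfies
\begin{equation}\label{frame}
A\|f\|_{L^2(\mu)}^2\le\int|\widehat{f\mu}(\lambda)|^2\,d\nu(\lambda)\le B\|f\|_{L^2(\mu)}^2,\qquad f\in L^2(\mu).
\end{equation}
Here $\widehat{f\mu}(\lambda)=\int f(x)e^{-2\pi i\lambda\cdot x}d\mu(x)$. Following \cite{DHW}, we call any positive Borel measure $\nu$ satisfying \eqref{frame} a \emph{frame measure}.

Lev \cite{Lev} observed that the surface measure on a compact piece of a smooth graph is frame-spectral, and asked about the whole sphere. Iosevich, Lai, Liu and Wyman \cite{ILLW} proved that there is no Fourier frame on the smooth boundary of a convex body with everywhere positive Gaussian curvature, whereas boundaries of polytopes do have one. Kolountzakis and Lai \cite{KL} excluded tight frames on certain self-intersecting plane curves. Chen and Liu \cite{CL} excluded frames on all compact immersed hypersurfaces with nonvanishing Gaussian curvature, and on the hemisphere. Recently Fan and Liu \cite{FL} treated closed convex hypersurfaces of finite type with at most one vanishing principal curvature at each point.

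All these obstructions concern hypersurfaces. On a closed hypersurface they use curvature together with the fact that every direction is normal somewhere. This fact holds in any codimension, which suggests two questions. Throughout, \emph{closed} means compact and without boundary, and submanifolds are embedded.

\medskip
{\bf (Qu 1):} Does the obstruction of \cite{ILLW} extend to closed submanifolds of higher codimension?

\medskip
{\bf (Qu 2):} Does a Fourier frame exist when that obstruction is absent?

\subsection{Main Results}
Let $M\subset\R^d$ be a closed submanifold of dimension $k\ge1$ and codimension $m=d-k\ge1$, with surface measure $\sigma$. We write $T_x$ and $N_x$ for its tangent and normal spaces, and $\II_x:T_x\times T_x\to N_x$ for its second fundamental form. A point $x$ is critical for the height function $h_\lambda(y)=\lambda\cdot y$ on $M$ exactly when $\lambda\in N_x$, and the Hessian is then $\lambda\cdot\II_x$. We call $x$ \emph{curved} if
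\[
\det(n\cdot\II_x)\ne0\qquad\text{for all }n\in N_x\setminus\{0\}.
\]
For $m=1$ this says that the Gaussian curvature at $x$ is nonzero. A property of smooth embeddings is \emph{generic} if it holds on a dense $G_\delta$ set of embeddings in the $C^\infty$ topology.

\begin{theorem}\label{main}
Let $M_0$ be a closed smooth manifold of dimension $k$, where $1\le k<d$. For a generic embedding $X:M_0\to\R^d$, the surface measure on $X(M_0)$ admits a Fourier frame if and only if $X(M_0)$ has no curved point. When frames exist, the ratio $B/A$ can be made arbitrarily close to $1$.

Moreover, there is $D=D(k,d)$ such that, for every closed smooth $k$-dimensional $M\subset\R^d$, the same conclusion holds for $P(M)$ for Lebesgue almost every polynomial map $P:\R^d\to\R^d$ of degree at most $D$ that embeds $M$.
\end{theorem}

We derive this from two theorems that involve no genericity. The first answers {\bf (Qu 1)}.

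\begin{theorem}\label{no}
If a closed $C^2$ submanifold of $\R^d$ has a curved point, then its surface measure has no frame measure. In particular it has no Fourier frame.
\end{theorem}

On a closed hypersurface a point farthest from the origin is curved. So the case $m=1$ contains the main theorem of \cite{ILLW}, and the results of \cite{CL,FL} for closed embedded hypersurfaces.

The second theorem uses \emph{simple folds}. These are degenerate critical points of height functions of the mildest kind, subject to explicit conditions given in Definitions \ref{fold} and \ref{simple}.

\begin{theorem}\label{yes}
Let $M\subset\R^d$ be a closed smooth submanifold, almost every point of which carries a simple fold. Then for each $\epsilon>0$ its surface measure admits a Fourier frame with $B/A\le1+\epsilon$.
\end{theorem}

The frames come from interference. Near a fold, two neighbouring critical points dominate $\widehat{f\sigma}$. We concentrate on the frequencies at which their contributions have opposite phases. These frequencies measure differences $f(x)-f(x')$, so they detect rapidly oscillating functions and nearly ignore slowly varying ones. Infinitely many such families can therefore be superposed without losing the upper frame bound. Cancellation between two nearby stationary points appears in \cite{FL}, for the curve $(t,t^3)$, as an obstacle to lower bounds for Fourier transforms.

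\begin{remark}\label{exceptions}
Genericity cannot be removed from Theorem \ref{main}. Let $M'$ be a closed submanifold of positive dimension, with surface measure $\sigma'$. Then $S^1\times M'$ has no curved point, because the normal to the circle is a degenerate direction. Suppose it had a frame measure $\nu$. Testing on functions of the first factor shows that the image of $|\widehat{\sigma'}(\lambda')|^2d\nu(\lambda,\lambda')$ under $(\lambda,\lambda')\mapsto\lambda$ would be a frame measure for the circle. This contradicts Theorem \ref{no}. We do not classify the exceptional embeddings.
\end{remark}

\subsection{The critical codimension}
If $n$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$, put $\rho(n)=8a+2^b$. Put $\rho(k/2)=0$ for odd $k$. Adams, Lax and Phillips \cite{ALP} proved that the largest dimension of a linear space of real symmetric $k\times k$ matrices whose nonzero members are all invertible is $\rho(k/2)+1$. Denson \cite{De} used this number in the study of Salem submanifolds. It also decides the frame problem.

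\begin{corollary}\label{threshold}
Let $M_0$ be a closed smooth $k$-manifold that embeds in $\R^{k+m}$.
\begin{enumerate}
\item If $m>\rho(k/2)+1$, then a generic embedding has frame-spectral surface measure.
\item If $m\le\rho(k/2)+1$, then there is a $C^2$-open and $C^1$-dense set of embeddings whose surface measures are not frame-spectral.
\end{enumerate}
\end{corollary}

Thus a generic closed surface in $\R^5$ has a Fourier frame, and the same statement in $\R^4$ is false. For odd $k$, codimension two is enough.

\begin{remark}
The theorem of \cite{ILLW} does not survive bending into one more dimension. Let $\partial K\subset\R^d\subset\R^{d+1}$ be a smooth convex boundary with positive Gaussian curvature. At each point of a $C^2$-small perturbation in $\R^{d+1}$, some $n\cdot\II_x$ is positive definite. A path from $n$ to $-n$ in $N_x\setminus\{0\}$ then meets a degenerate normal, so no point is curved. By Theorem \ref{main}, a generic small perturbation is frame-spectral.
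\end{remark}

Section 2 contains the proof of Theorem \ref{no}. Folds are introduced in Section 3 and used in Section 4 to prove Theorem \ref{yes}. Theorem \ref{main} and Corollary \ref{threshold} are proved in Section 5.

\section{Proof of Theorem \ref{no}}

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the parameters being varied. The ball of radius $R$ about the origin is $B_R$. Theorem \ref{no} follows at once from two lemmas with incompatible conclusions.

\begin{lemma}\label{sparse}
Let $M$ be closed and $C^2$, and let $\nu$ satisfy the upper bound in \eqref{frame} for $\sigma$. Then $\nu(B_R)\lesssim R^k$ for $R\ge1$, and $\liminf_{R\to\infty}R^{-k}\nu(B_R)=0$.
\end{lemma}

\begin{lemma}\label{dense}
If in addition $M$ has a curved point and $\nu$ is a frame measure, then $\nu(B_R)\gtrsim R^k$ for all large $R$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{sparse}.}
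For large $R$ and $x\in M$, let $f_x$ be the indicator function of $\{y\in M:|y-x|\le1/R\}$. This set has measure comparable to $R^{-k}$. If $|\lambda\cdot(y-x)|\le1/10$ on it, then
\begin{equation}\label{cap}
|\widehat{f_x\sigma}(\lambda)|\gtrsim R^{-k}.
\end{equation}
This applies when $|\lambda|\le R/10$, so the upper frame bound gives $\nu(B_{R/10})\lesssim R^k$.

Now let $R\le|\lambda|\le cR^2$, with $c>0$ a small constant, and let $x_\lambda$ maximize $h_\lambda$ on $M$. Then $\lambda\in N_{x_\lambda}$. Since $M$ is $C^2$, on the support of $f_x$ we have
\[
|\lambda\cdot(y-x)|\lesssim|\lambda|\big(|x-x_\lambda|R^{-1}+R^{-2}\big).
\]
Hence \eqref{cap} holds whenever $|x-x_\lambda|\le cR/|\lambda|$, and these $x$ form a set of measure $\gtrsim(R/|\lambda|)^k$. Integrating the upper frame bound for $f_x$ over $x\in M$ gives
\[
\int_{R\le|\lambda|\le cR^2}|\lambda|^{-k}\,d\nu(\lambda)\lesssim1.
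\]
By Fubini's theorem and the first assertion, $\int_R^{cR^2}t^{-k}\nu(B_t)\,dt/t\lesssim1$. If the lower limit were positive, this integral would be $\gtrsim\log R$. \qquad$\Box$

\medskip
In the next proof, averaging over exponential test functions comes from \cite{ILLW}, and the use of a local stationary phase lower bound comes from \cite{CL}. A $C^2$ phase is too rough for stationary phase, so we smooth it and control the error by the upper frame bound itself.

\medskip
\noindent{\bf Proof of Lemma \ref{dense}.}
After a rigid motion, the curved point is $0$, and near it $M$ agrees with the graph of some $F\in C_c^2(\R^k,\R^m)$ with $F(0)=0$ and $DF(0)=0$. Write $\lambda=(\zeta,z)\in\R^k\times\R^m$ and
\[
Ef(\lambda)=\int f(u)e^{-2\pi i(\zeta\cdot u+z\cdot F(u))}\,du.
\]
For small $\eta>0$, after changing $A$ and $B$, we have
$A\|f\|_2^2\le\int|Ef|^2d\nu\le B\|f\|_2^2$ for all $f\in L^2(B_{3\eta})$.

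Take a real $\psi\in C_c^\infty(\R^k)$ with integral $1$ whose moments of orders $1$ and $2$ vanish. Put $F_j=F*2^{jk}\psi(2^j\cdot)$ and $g_j=4^j(F-F_j)$. Then $F_j\to F$ in $C^2$, and
\begin{equation}\label{mollify}
\|g_j\|_\infty\lesssim1,\qquad\sum_j\|g_j\|_2^2<\infty,\qquad
\|\partial^\alpha F_j\|_\infty\lesssim_\alpha2^{j(|\alpha|-2)}\quad(|\alpha|\ge2).
\end{equation}
The middle assertion follows from Plancherel's theorem, since $|1-\widehat\psi(\xi)|\lesssim\min(1,|\xi|^3)$ gives $\sum_j16^j|1-\widehat\psi(2^{-j}\xi)|^2\lesssim|\xi|^4$.

Define $E_j$ like $E$, with $F_j$ in place of $F$, and let $\Omega_j=\{4^{j-1}<|\lambda|\le4^j\}$. Expanding $e^{2\pi iz\cdot(F-F_j)}$ in a power series gives
\[
E_jf(\lambda)-Ef(\lambda)=\sum_{\alpha\ne0}\frac{(2\pi i4^{-j}z)^\alpha}{\alpha!}E(fg_j^\alpha)(\lambda).
\]
On $\Omega_j$ we have $|4^{-j}z|\le1$. Applying the upper frame bound to each term, we obtain
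\begin{equation}\label{error}
\int_{\Omega_j}|E_jf-Ef|^2\,d\nu\lesssim\|f\|_\infty^2\|g_j\|_2^2.
\end{equation}

Since $0$ is curved, $H_z=D^2(z\cdot F)(0)$ satisfies $|H_zy|\ge2c|z||y|$ for some $c>0$. Choose $\eta$ so small that, for all large $j$,
\[
\|DF_j\|\le\tfrac12,\qquad\|D^2(z\cdot F_j)-H_z\|\le c|z|\qquad\text{on }B_{3\eta}.
\]
Then $\nabla(z\cdot F_j)$ multiplies distances in $B_{3\eta}$ by at least $c|z|$. By the contraction principle, for each $u\in B_\eta$ its image of $\overline{B_{2\eta}}$ contains the ball of radius $c\eta|z|$ about $\nabla(z\cdot F_j)(u)$. We need the following estimates, which we prove afterwards.

\medskip
\noindent{\bf Claim:} Fix $a\in C_c^\infty(B_{3\eta})$ and $\delta>0$. For large $j$, uniformly in $\zeta\in\R^k$ and $|z|\le4^j$:
\begin{enumerate}
\item[(i)] if $|\zeta+\nabla(z\cdot F_j)|\ge\delta4^j$ on $\supp a$, then $|E_ja(\zeta,z)|\lesssim2^{-j(k+1)}$;
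\item[(ii)] if $|z|\ge\delta4^j$, then $|E_ja(\zeta,z)|\lesssim2^{-jk}$;
\item[(iii)] if $|z|\ge\delta4^j$ and $\zeta+\nabla(z\cdot F_j)$ vanishes at a point $u_*$ with $a(u_*)=1$, then $|E_ja(\zeta,z)|\gtrsim2^{-jk}$.
\end{enumerate}

\medskip
Fix a large $j_0$. Let $\mathcal N$ consist of those $\lambda\in\Omega_j$, $j\ge j_0$, for which $\zeta+\nabla(z\cdot F_j)$ has a zero in $\overline{B_{2\eta}}$. On $\mathcal N$ we have $|z|\ge|\lambda|/2$. Apply (iii) to a function $a$ equal to $1$ on $\overline{B_{2\eta}}$. By \eqref{mollify} and \eqref{error},
\begin{equation}\label{summable}
\int_{\mathcal N}|\lambda|^{-k}d\nu\lesssim\sum_{j\ge j_0}\int_{\Omega_j}|E_ja|^2d\nu<\infty.
\end{equation}
There is also $\epsilon>0$ such that $|\zeta+\nabla(z\cdot F_j)|\ge2\epsilon|\lambda|$ on $B_\eta$ for all $\lambda\in\Omega_j\setminus\mathcal N$, $j\ge j_0$. Indeed, the left side is at least $|\zeta|/2$ if $|z|\le|\zeta|$, and at least $c\eta|z|$ otherwise.

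Fix $a_0\in C_c^\infty(B_\eta)$ with $\|a_0\|_2=1$, and put $f_\xi(u)=a_0(u)e^{2\pi i\xi\cdot u}$. Then $E_jf_\xi(\zeta,z)=E_ja_0(\zeta-\xi,z)$. For large $R$ and $|\xi|\le\epsilon R$, we use (ii) on $\mathcal N$, (i) off $\mathcal N$, and \eqref{error}, to get
\[
\int_{|\lambda|\ge R}|Ef_\xi|^2d\nu\lesssim\sum_{4^j\ge R}\|g_j\|_2^2+\int_{|\lambda|\ge R}\big(\mathbf 1_{\mathcal N}|\lambda|^{-k}+|\lambda|^{-k-1}\big)d\nu.
\]
The right side tends to $0$ by \eqref{mollify}, \eqref{summable} and Lemma \ref{sparse}. So for large $R$ we have $\int_{B_R}|Ef_\xi|^2d\nu\ge A/2$ whenever $|\xi|\le\epsilon R$. By Plancherel's theorem, $\int_{\R^k}|Ef_\xi(\lambda)|^2d\xi=1$ for every $\lambda$. Integration in $\xi$ now yields $\nu(B_R)\gtrsim R^k$.

\medskip
\noindent{\it Proof of the claim:}
Substitute $u=u_*+2^{-j}y$, with $u_*=0$ in cases (i) and (ii). Then
\[
2^{jk}E_ja=\int a(u_*+2^{-j}y)e^{-2\pi i\Phi(y)}dy,
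\]
and by \eqref{mollify} each derivative of $\Phi$ of order at least two is uniformly bounded. Split the integral by a smooth partition of unity at unit scale, and choose a point $y_l$ in the support of each nonzero piece. Apart from a unimodular factor, that piece is the Fourier transform at $\nabla\Phi(y_l)$ of a function from a bounded subset of $C_c^\infty$. It is therefore $O_N((1+|\nabla\Phi(y_l)|)^{-N})$ for every $N$.

In case (i) there are $O(2^{jk})$ pieces, each with $|\nabla\Phi(y_l)|\ge\delta2^j$. In case (ii) we have $|\nabla\Phi(y_l)-\nabla\Phi(y_{l'})|\gtrsim|y_l-y_{l'}|$, so the sum is $O(1)$.

In case (iii) we have $|\nabla\Phi(y_l)|\gtrsim|y_l|$, so the pieces outside $B_Y$ contribute $O(1/Y)$. The same holds for the Fresnel integral with amplitude $1$ and phase $\Phi(0)+\frac12D^2\Phi(0)y\cdot y$, whose modulus is $|\det D^2\Phi(0)|^{-1/2}\gtrsim1$. The functions $D^2F_j$ are equicontinuous, so on any fixed ball the two integrands differ uniformly by $o(1)$ as $j\to\infty$. Taking first $Y$ and then $j$ large proves (iii). \qquad$\Box$

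\section{Folds of the Gauss map}

From now on $M$ is smooth. On the normal bundle $NM=\{(x,n):n\in N_x\}$, let $\pi(x,n)=x$ and $G(x,n)=n$. The points of $G^{-1}(\lambda)$ correspond to the critical points of $h_\lambda$. With respect to the measure $d\sigma(x)\,dn$, the Jacobian of the Gauss map $G$ is
\[
\kappa(x,n)=|\det(n\cdot\II_x)|.
\]

\begin{definition}\label{fold}
A pair $(x_0,n_0)\in NM$ is a \emph{fold} if the kernel of $n_0\cdot\II_{x_0}$ is spanned by one unit vector $v$, the third derivative of $h_{n_0}$ at $x_0$ in the direction $v$ is nonzero, and $\II_{x_0}(v,v)\ne0$.
\end{definition}

Since $\II_{x_0}(v,v)\perp n_0$, folds in this sense occur only when $m\ge2$.

Given a fold, apply a rigid motion so that $x_0=0$, $v=e_1$, and $M$ is locally the graph of $F:\R^k\to\R^m$ with $DF(0)=0$. Write $n_0=(0,z_0)$ and $\phi_z=z\cdot F$. Then $(u,z)$ are coordinates on $NM$ in which
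\[
G(u,z)=(-\nabla\phi_z(u),z).
\]
We have $D^2\phi_{z_0}(0)=\operatorname{diag}(0,H)$ with $H$ invertible. For $s\in\R$ and $b\in\R^{k-1}$ consider the equation
\begin{equation}\label{partner}
\int_0^1D^2\phi_z\big(u+\theta s(1,b)\big)(1,b)\,d\theta=0.
\end{equation}
When $s\ne0$, it says that $\nabla\phi_z(u+s(1,b))=\nabla\phi_z(u)$. It holds at $(u,z,s,b)=(0,z_0,0,0)$, where its Jacobian in $(s,b)$ is
\begin{equation}\label{jac}
\tfrac12\partial_1^3\phi_{z_0}(0)\det H\ne0.
\end{equation}
The implicit function theorem gives unique small solutions $s(u,z)$ and $b(u,z)$, which are smooth. Define
\[
\tau_z(u)=u+s(u,z)\big(1,b(u,z)\big),\qquad\iota(u,z)=(\tau_z(u),z).
\]
If $k=1$, the variable $b$ is absent and $\det H=1$.

\begin{lemma}\label{geometry}
A fold has arbitrarily small neighbourhoods $O\subset NM$ with the following properties.
\begin{enumerate}
\item[(a)] The map $\iota$ is an involution of $O$, and $s\circ\iota=-s$. Two distinct points of $O$ have the same image under $G$ if and only if $\iota$ exchanges them.
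\item[(b)] We have $\nabla_zs\ne0$, and $\kappa$ is $|s|$ times a smooth positive function.
\item[(c)] There is a smooth function $\Delta$ near $n_0$ with $\nabla\Delta(n_0)=v$ and $|\Delta\circ G|\lesssim s^2$ on $O$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Equation \eqref{partner} is unchanged when $(u,s)$ is replaced by $(u+s(1,b),-s)$. By uniqueness, $s\circ\iota=-s$ and $b\circ\iota=b$. So $\iota$ is an involution, and we may replace $O$ by $O\cap\iota(O)$. Clearly $G\circ\iota=G$. Conversely, suppose $\nabla\phi_z(u)=\nabla\phi_z(u')$ with $u\ne u'$. The average of $D^2\phi_z$ on the segment $[u,u']$ annihilates $u'-u$ and is close to $\operatorname{diag}(0,H)$. Hence $u'-u=s(1,b)$ with $s$ and $b$ small, and $u'=\tau_z(u)$. This proves (a).

Differentiating the first component of \eqref{partner} at $(0,z_0)$ gives
\[
\tfrac12\partial_1^3\phi_{z_0}(0)\,ds=-d\big(\partial_1^2\phi_z(u)\big).
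\]
At that point, therefore, $\partial_{u_1}s=-2$, and $\nabla_zs$ is a nonzero multiple of $\partial_1^2F(0)=\II_{x_0}(v,v)$. The function $\det D^2\phi_z(u)$ vanishes on $\{s=0\}$ by \eqref{partner}. Its differential at $(0,z_0)$ is $\det H\,d(\partial_1^2\phi_z(u))\ne0$. This proves (b).

At $(0,z_0)$ the differential of $G$ has kernel $\R\partial_{u_1}$ and range $v^\perp$. So $G$ embeds $\{s=0\}$ locally as a hypersurface with normal $v$ at $n_0$. Let $\Delta$ be a defining function of this hypersurface with $\nabla\Delta(n_0)=v$. Then $\Delta\circ G=sq$ with $q$ smooth. By (a) we have $q\circ\iota=-q$, so $q$ vanishes on $\{s=0\}$. This proves (c). \qquad$\Box$

\medskip
For $\mathbf z=(z_1,\dots,z_k)\in(\R^m)^k$ near $(z_0,\dots,z_0)$, put
\[
\Gamma(u,\mathbf z)=\tau_{z_k}\circ\dots\circ\tau_{z_1}(u).
\]

\begin{definition}\label{simple}
A fold $(x_0,n_0)$ is \emph{simple} if
\begin{enumerate}
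\item[(S1)] every critical point $y\ne x_0$ of $h_{n_0}$ is nondegenerate and has $v\notin T_y$;
\item[(S2)] some $k\times k$ minor of $D_{\mathbf z}\Gamma(0,\mathbf z)$ does not vanish to infinite order at $(z_0,\dots,z_0)$.
\end{enumerate}
We then say that $x_0$ \emph{carries a simple fold}.
\end{definition}

Condition (S2) is modelled on the curvature condition of Christ, Nagel, Stein and Wainger \cite{CNSW}. It does not depend on coordinates. Indeed, $\iota$ is characterized by Lemma \ref{geometry}(a), and $\Gamma(0,\cdot)$ is the endpoint map $x_k$ on the manifold of chains $x_i=\pi\iota(x_{i-1},n_i)$, $n_i\in N_{x_{i-1}}$, $1\le i\le k$.

\section{Fourier frames on submanifolds with folds}

If $\nu$ satisfies the upper bound in \eqref{frame} for $\sigma$, let $S_\nu$ be the positive operator on $L^2(\sigma)$ with
\[
\langle S_\nu f,f\rangle=\int|\widehat{f\sigma}|^2\,d\nu.
\]
Let $\cC$ be the set of operators $S_\nu$ with $\nu$ a finite positive measure. They have bounded kernels, so they are compact. Let $\cC'$ be the set of limits of sequences from $\cC$ in the weak operator topology. Both sets are convex cones. We identify a bounded function with the operator of multiplication by it.

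The construction rests on two lemmas, whose proofs follow that of Theorem \ref{yes}.

\begin{lemma}\label{local}
If $x_0$ carries a simple fold, then it has a neighbourhood $U$ in $M$ such that for every nonnegative $w\in C_c^\infty(U)$ there are $T_j,W_j\in\cC'$ with
\begin{equation}\label{property}
\|W_j-w\|\to0,\qquad T_j\to0\text{ weakly},\qquad T_j-W_j\text{ compact}.
\end{equation}
\end{lemma}

\begin{lemma}\label{glue}
Let $w\ge0$ be bounded, and let $T_j,W_j\in\cC'$ satisfy \eqref{property}. Then for every $\epsilon>0$ there is a positive measure $\nu$ with $\|S_\nu-w\|\le\epsilon$.
\end{lemma}

We pass from measures to sets by the following result.

\begin{theorem}[Freeman and Speegle \cite{FS}, Bownik \cite{Bo}]\label{sampling}
Let $\Psi$ be a bounded measurable map from a $\sigma$-finite measure space $(Y,\nu)$ to a separable Hilbert space, with $\int|\langle f,\Psi(t)\rangle|^2d\nu(t)=\|f\|^2$ for all $f$. Then there are points $t_j\in Y$, possibly repeated, such that $(\Psi(t_j))$ is a frame. The ratio of its bounds can be made arbitrarily close to $1$.
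\end{theorem}

The last sentence is the refinement in \cite{Bo}. It is needed only for our assertions about $B/A$.

\medskip
\noindent{\bf Proof of Theorem \ref{yes}.}
Let $0<\epsilon<1$. The neighbourhoods from Lemma \ref{local} cover an open set of full measure. On this set take a countable smooth partition of unity $(w_i)$, with each $w_i$ compactly supported in one of the neighbourhoods. Lemma \ref{glue} gives $\nu_i$ with $\|S_{\nu_i}-w_i\|\le2^{-i}\epsilon$. Then $\nu=\sum_{i\ge1}\nu_i$ satisfies $\|S_\nu-I\|\le\epsilon$, and $\nu$ is locally finite by Lemma \ref{sparse}.

Put $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$ and apply Theorem \ref{sampling} to $\Psi(\lambda)=S_\nu^{-1/2}e_\lambda$. We get a frame $(e_{\lambda_j})$ with $B/A\le(1+\epsilon)^2/(1-\epsilon)$. Finally, move the $\lambda_j$ to distinct points $\lambda_j'$ with $\sum_j\|e_{\lambda_j}-e_{\lambda_j'}\|^2$ small. This changes the frame bounds by as little as we wish. Since $\epsilon$ is arbitrary, the theorem follows. \qquad$\Box$

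\medskip
\noindent{\bf Proof of Lemma \ref{local}.}
\emph{Step 1: a density near the fold.}
By Lemma \ref{geometry}(a) and (S1), all critical points of $h_{n_0}$ are isolated, so there are finitely many. Call those other than $x_0$ by the names $y_3,y_4,\dots$. Take $O$ as in Lemma \ref{geometry}, so small that:
\begin{itemize}
\item the closure of $\pi(O)$ contains no $y_i$;
\item $(x,s,t)$ are coordinates on $O$, where $t$ consists of $m-1$ of the components of $z$;
\item for some minor $\mathcal D(u,\mathbf z)$ of $D_{\mathbf z}\Gamma$, one fixed derivative $\partial_{\mathbf z}^\alpha\mathcal D$ is nonzero whenever $u,z_1,\dots,z_k$ occur as coordinates of points of $O$.
\end{itemize}
The last two requirements can be met by Lemma \ref{geometry}(b) and (S2). In these coordinates $dn=\gamma(x,s,t)\,ds\,dt$ with $\gamma$ smooth and positive, and
\begin{equation}\label{iota}
\iota(x,s,t)=(x+O(s),-s,t).
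\end{equation}

Take a small ball $V$ about $n_0$. Since $M$ is compact, $G^{-1}(V)\setminus O$ consists of smooth sheets $\{(x_i(\lambda),\lambda):\lambda\in V\}$, $i\ge3$, with $x_i(\lambda)$ close to $y_i$. By (S1), $v$ has a nonzero projection on each $N_{y_i}$. We may therefore shrink $V$ so that for each $x\in x_i(V)$, $i\ge3$, there is a unit vector $e\in N_x$ with
\begin{equation}\label{transverse}
e\cdot\nabla\Delta\gtrsim1\quad\text{on }V.
\end{equation}

Choose a neighbourhood $U$ of $x_0$, a number $s_0>0$ and a smooth function $\beta(t)\ge0$ of integral $1$ such that $\overline U\times[-s_0,s_0]\times\supp\beta$ is a compact subset of $O\cap G^{-1}(V)$. Fix $0\le a\in C_c^\infty((1,2))$ of integral $1$. Given $w$, for small $r>0$ put
\[
q_r(x,s,t)=\frac{w(x)\beta(t)a(s/r)}{2r\,\gamma(x,s,t)}.
\]
By Lemma \ref{geometry}, $G$ maps $O\cap\{s>0\}$ diffeomorphically onto an open set. Hence there is a nonnegative $g_r\in C_c^\infty(V)$, supported in that open set, with
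\[
g_r\circ G=q_r+q_r\circ\iota\quad\text{on }O.
\]
For $\lambda\in\supp g_r$, all critical points of $h_\lambda$ are nondegenerate. Two of them, $x_1(\lambda)$ and $x_2(\lambda)$, come from $O$, with $s>0$ and $s<0$ respectively. They satisfy $0<|x_1-x_2|\lesssim r$. All other distances between critical points are $\gtrsim1$.

\medskip
\emph{Step 2: two elements of $\cC'$.}
Fix a small $r$. For $f\in C^\infty(M)$, stationary phase gives
\begin{equation}\label{phase}
L^{k/2}\widehat{f\sigma}(L\lambda)=\sum_i\kappa_i^{-1/2}e^{-2\pi\mathrm i\theta_i}f(x_i)+O(L^{-1}),\qquad L\to\infty,
\end{equation}
uniformly for $\lambda\in\supp g_r$. Here $\kappa_i=\kappa(x_i(\lambda),\lambda)$ and
\[
\theta_i=L\lambda\cdot x_i(\lambda)+\tfrac18\operatorname{sgn}(\lambda\cdot\II_{x_i}),
\]
where the signature $\operatorname{sgn}$ is locally constant. Since $\lambda\in N_{x_i}$, we have $\nabla_\lambda\theta_i=Lx_i$.

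Let $J=\lfloor r^{-1/2}\rfloor$, and let
\[
p(\theta)=\sum_{|l|<J}(-1)^l\Big(1-\frac{|l|}J\Big)e^{2\pi\mathrm il\theta}\ge0
\]
be the Fej\'er kernel centred at $1/2$. Let $\nu_L$ be the image of $L^kg_r(\lambda)p(\theta_1-\theta_2)\,d\lambda$ under $\lambda\mapsto L\lambda$. Then
$\nu_L\le C_rL^{k-d}e^{-\pi|\lambda|^2/L^2}d\lambda$.
The operator of the measure on the right has kernel $C_rL^ke^{-\pi L^2|x-y|^2}$. By Schur's test, $\sup_{L\ge1}\|S_{\nu_L}\|<\infty$.

Insert \eqref{phase} into $\langle S_{\nu_L}f,f\rangle$, and expand both the square and $p$. The term with indices $(i,j,l)$ is an oscillatory integral in $\lambda$ whose phase has gradient
\[
L\big(x_i-x_j-l(x_1-x_2)\big).
\]
Since $Jr$ is small, this vanishes nowhere on $\supp g_r$ unless $(i,j,l)$ is $(i,i,0)$, $(1,2,1)$ or $(2,1,-1)$. In those cases the phase is identically zero. All other terms tend to $0$, so $\langle S_{\nu_L}f,f\rangle$ tends to
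\begin{equation}\label{limit}
\int g_r\Big(\sum_i\frac{|f(x_i)|^2}{\kappa_i}-2\Big(1-\frac1J\Big)\operatorname{Re}\frac{f(x_1)\overline{f(x_2)}}{\sqrt{\kappa_1\kappa_2}}\Big)d\lambda.
\end{equation}
On each sheet $d\lambda=\kappa\,d\sigma\,dn$. Thus \eqref{limit} is the quadratic form of
\[
T_r=W_r-(1-1/J)K_r,
\]
where $W_r(x)=\int_{N_x}g_r(n)\,dn$ and $K_r$ is the self-adjoint operator
\[
K_rf(x)=\int_{\{n:(x,n)\in O\}}g_r(n)\Big(\frac{\kappa}{\kappa\circ\iota}\Big)^{1/2}f\big(\pi\iota(x,n)\big)\,dn.
\]
The inequality $2|XY|\le|X|^2+|Y|^2$, applied to the cross term in \eqref{limit}, gives $\|K_r\|\le\|W_r\|_\infty$. By polarization and the uniform bound on $S_{\nu_L}$, we have $S_{\nu_L}\to T_r$ weakly. So $T_r\in\cC'$. The same argument with $p\equiv1$ shows that $W_r\in\cC'$.

\medskip
\emph{Step 3: the limit $r\to0$.}
By construction $\int q_r\,dn=w(x)/2$. By \eqref{iota}, $\int q_r\circ\iota\,dn=w(x)/2+O(r)$ uniformly in $x$. To estimate the other sheets, note that $g_r\lesssim1/r$, and that $|\Delta|\lesssim r^2$ on $\supp g_r$ by Lemma \ref{geometry}(c). For $x\in x_i(V)$ with $i\ge3$, the set $N_x\cap\supp g_r$ therefore has measure $O(r^2)$, by \eqref{transverse}. These sheets contribute $O(r)$ to $W_r$. We conclude that $\|W_r-w\|_\infty\lesssim r$.

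Lemma \ref{geometry}(b) and \eqref{iota} give $\kappa/\kappa\circ\iota=1+O(s)$. Hence $K_rf\to wf$ uniformly for continuous $f$. The $K_r$ are uniformly bounded, so $K_r\to w$ strongly, and $T_r\to0$ strongly.

\medskip
\emph{Step 4: $K_r$ is compact.}
As $K_r$ is self-adjoint, it is enough to show that its power $K_r^k$ is compact. In the coordinates $u$,
\[
K_r^kf(u)=\int\omega(u,\mathbf z)f(\Gamma(u,\mathbf z))\,d\mathbf z,
\]
with $\omega$ smooth and compactly supported. Let $m_\delta(u)$ be the measure of
\[
\{\mathbf z:(u,\mathbf z)\in\supp\omega,\ |\mathcal D(u,\mathbf z)|\le\delta\}.
\]
On $\supp\omega$ the derivative $\partial_{\mathbf z}^\alpha\mathcal D$ has no zeros. So for each $u$ the zeros of $\mathcal D(u,\cdot)$ there lie in finitely many smooth hypersurfaces, and $m_\delta(u)\downarrow0$ as $\delta\downarrow0$. The functions $m_\delta$ are upper semicontinuous, so the convergence is uniform by Dini's theorem.

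Using a smooth cutoff, write $\omega=\omega'+\omega''$, with $|\mathcal D|\ge\delta/2$ on $\supp\omega'$, $|\mathcal D|\le\delta$ on $\supp\omega''$, and $|\omega''|\le|\omega|$. On $\supp\omega'$ we can locally replace $k$ of the scalar variables in $\mathbf z$ by $\Gamma$. The corresponding operator has a bounded kernel and is compact. For the other part, the Cauchy--Schwarz inequality gives
\[
\int\Big|\int\omega''f(\Gamma)\,d\mathbf z\Big|^2du\lesssim\|m_\delta\|_\infty\iint_{\supp\omega}|f(\Gamma)|^2\,du\,d\mathbf z\lesssim\|m_\delta\|_\infty\|f\|_2^2.
\]
The last step holds because, on $\supp\omega$, each map $\Gamma(\cdot,\mathbf z)$ is injective with Jacobian bounded away from zero. Thus $K_r^k$ is a norm limit of compact operators.

Steps 2--4 give \eqref{property} along any sequence $r\to0$. \qquad$\Box$

\medskip
The next proof uses convex combinations to turn weak convergence into norm convergence, as in the construction of quasicentral approximate units \cite{Ar}.

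\medskip
\noindent{\bf Proof of Lemma \ref{glue}.}
Suppose a sequence of compact operators tends to $0$ in the weak operator topology. It is bounded, so it tends to $0$ weakly in the Banach space of compact operators, whose dual is the trace class. By Mazur's theorem, every tail of the sequence has convex combinations of arbitrarily small norm.

Fix an orthonormal basis of $L^2(\sigma)$. For a bounded real sequence $a$, write
\[
[a]=w^{1/2}\operatorname{diag}(a)\,w^{1/2}.
\]
Let $\mathbf 1_j$ be the indicator sequence of $\{1,\dots,j\}$, and $P_j=\operatorname{diag}(\mathbf 1_j)$. A \emph{cutoff beyond $N$} is a finite convex combination of the $\mathbf 1_j$ with $j\ge N$. It takes values in $[0,1]$, equals $1$ up to the index $N$, and has finite support. For all $\delta>0$ and all $N$ we have:
\begin{enumerate}
\item[(A)] Some cutoff $\chi$ beyond $N$ satisfies $\dist([1-\chi],\cC')<\delta$.
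\item[(B)] If $\dist([a],\cC')<\delta$, then some cutoff $\psi$ beyond $N$ satisfies $\dist([a\psi],\cC)<\delta$.
\end{enumerate}
For (A), apply Mazur's theorem to a distant tail of the compact operators $T_j-W_j+[\mathbf 1_j]$, which tend weakly to $0$. If $c_j$ are the resulting weights and $\chi=\sum c_j\mathbf 1_j$, then
\[
\sum c_jT_j-[1-\chi]=\sum c_j(T_j-W_j+[\mathbf 1_j])+\sum c_j(W_j-w)
\]
has small norm. For (B), choose $S_j\in\cC$ converging weakly to $[a]+E$, where $\|E\|<\delta$. The operators $S_j-[a\mathbf 1_j]-P_jEP_j$ are compact and tend weakly to $0$. Take a convex combination of them, with $j\ge N$, of norm less than $\delta-\|E\|$. Since $\|P_jEP_j\|\le\|E\|$, this proves (B).

Fix an integer $J\ge1$ and put $\chi_1=\dots=\chi_J=0$. Note that $\dist([1],\cC')=0$ by \eqref{property}. Using (A) and (B) alternately, choose cutoffs in the order
\[
\chi_{J+1},\ \psi_1,\ \chi_{J+2},\ \psi_2,\ \dots,
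\]
each strictly beyond the supports of all the preceding ones, so that
\[
\dist([1-\chi_i],\cC')<2^{-i},\qquad\dist([(1-\chi_i)\psi_i],\cC)<2^{-i}.
\]
Since $\psi_i=1$ on the support of $\chi_i$, we have $(1-\chi_i)\psi_i=\psi_i-\chi_i$. The listed cutoffs increase pointwise to $1$, so
\[
\sum_{i\ge1}(\psi_i-\chi_i)=J+\sum_{i\ge1}(\psi_i-\chi_{J+i})
\]
takes values in $[J,J+1]$. Choose finite measures $\nu_i$ with $\|S_{\nu_i}-[\psi_i-\chi_i]\|<2^{-i}$, and set $\nu=J^{-1}\sum_i\nu_i$. Summing the quadratic forms gives
\[
w-1/J\le S_\nu\le(1+1/J)w+1/J.
\]
It remains to take $J$ large. \qquad$\Box$

\section{Generic embeddings: Proof of Theorem \ref{main} and Corollary \ref{threshold}}

For $m=1$ every embedding has a curved point, and Theorem \ref{main} reduces to Theorem \ref{no}. We therefore assume $m\ge2$ in its proof. Let $\mathcal F_N$ be the linear space of $N$-jets at $0$ of maps $F=(F_1,\dots,F_m):\R^k\to\R^m$ with
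\[
F(0)=0,\qquad DF(0)=0,\qquad D^2F_1(0)e_1=0.
\]
Put $z_0=(1,0,\dots,0)$. The following lemma is proved at the end of the section.

\begin{lemma}\label{jets}
There are $N\ge3$ and a nonzero polynomial $Q$ on $\mathcal F_N$ with this property: if $Q$ does not vanish at the jet of $F$, then $(u,z)=(0,z_0)$ is a fold of the graph of $F$ and satisfies {\rm(S2)}.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{main}.}
Call a point \emph{regular} if it is curved or carries a simple fold. By Theorems \ref{no} and \ref{yes}, the conclusion holds for any submanifold on which almost every point is regular.

Fix $M$ and let $D=2N+1$. By Hermite interpolation, polynomials of degree at most $D$ can have arbitrary $N$-jets at any two distinct points. Let $\mathcal U$ be the open set of polynomial maps $\R^d\to\R^d$ of degree at most $D$ that embed $M$. Let $Z$ consist of the quadruples $(P,x,n,\ell)$ such that:
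\begin{itemize}
\item $P\in\mathcal U$, $x\in M$, and $n$ is a unit normal to $P(M)$ at $P(x)$;
\item the kernel of the Hessian of $n\cdot P|_M$ at $x$ is the line $\ell\subset T_x$;
\item the second fundamental form of $P(M)$ satisfies $\II(v,v)\ne0$, where $v$ spans $dP_x(\ell)$.
\end{itemize}
For fixed $(x,n,\ell)$, the requirements that $x$ be critical and that the Hessian annihilate $\ell$ are $2k$ independent linear equations in $P$. So $Z$ is an open subset of a vector bundle over the manifold of triples $(x,n,\ell)$.

The projection $Z\to\mathcal U\times M$ is also a submersion. Indeed, after forgetting $\ell$, the set $Z$ is locally given by $\det(n\cdot\II)=0$. The gradient of this determinant along the unit normal sphere is a nonzero multiple of $\II(v,v)$.

\medskip
\emph{Step 1: for almost every $(P,x)$, either $P(x)$ is curved or the fibre of $Z$ over $(P,x)$ is nonempty.}
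Fix $x$ and the $1$-jet of $P$ at $x$. The second fundamental form, viewed as a tuple $(A_1,\dots,A_m)$ of symmetric matrices, is a surjective affine function of the remaining parameters. By parametric transversality, for almost every tuple the map $z\mapsto\sum z_iA_i$ on $\R^m\setminus\{0\}$ is transverse to each manifold of symmetric matrices of fixed corank.

If the point is not curved, this map meets the manifold of some corank $j\ge1$. That manifold is locally defined by the vanishing of a symmetric $j\times j$ Schur complement. Transversality says that the Schur complement is a submersion as a function of $z$, so it takes a value of corank one. At such a $z$, with kernel vector $v$, transversality says exactly that $(A_iv\cdot v)_i\ne0$. Normalizing $z$ gives a point of the fibre.

\medskip
\emph{Step 2: almost every point of $Z$ is a simple fold.}
Fix $(x,n,\ell)$ and the $1$-jet of $P$ at $x$. This fixes the line $\R v$, and we choose coordinates as in Section 3 with $n=(0,z_0)$. In them write $P|_M=(P',P'')\in\R^k\times\R^m$, so that $F=P''\circ(P')^{-1}$. Once the $N$-jet of $P'$ at $x$ is also fixed, the jet of $F$ is an affine function of the remaining parameters, onto $\mathcal F_N$. By Lemma \ref{jets}, almost every $P$ gives a fold satisfying (S2).

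For (S1), fix the whole $N$-jet of $P$ at $x$. At each $y\ne x$, the $2$-jet of $P|_M$ is still a surjective affine function of the parameters. Criticality of $n\cdot P|_M$ at $y$ imposes $k$ conditions on this jet. Degeneracy of the Hessian imposes at least one more. The requirement $v\in dP_y(T_y)$ imposes $m-1\ge1$ more, because $v\in n^\perp$ and $dP_y(T_y)$ is a $k$-plane in the $(d-1)$-dimensional space $n^\perp$. Hence the pairs $(P,y)$ violating (S1) lie in countably many submanifolds of codimension at least $k+1$. Since $y$ has $k$ parameters, the corresponding $P$ form a null set.

By Fubini's theorem for the submersion $Z\to\mathcal U\times M$, for almost every $(P,x)$ the fibre is either empty or contains a simple fold. With Step 1, this shows that for almost every $P$, almost every point of $P(M)$ is regular. The second assertion of the theorem follows.

\medskip
\emph{Step 3: category.}
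We check that the pairs $(X,x)$ for which $X(x)$ is a regular point of $X(M_0)$ form an open set. Being curved is an open condition. Suppose that $X(x)$ carries a simple fold, and keep the coordinates of Section 3 while perturbing $X$ and $x$. On a fixed neighbourhood, $s$ and $b$ vary continuously in $C^\infty$. Since $\nabla_zs\ne0$, the equation $s=0$ has a solution $z$ near $z_0$ over the new point. This is again a fold, and (S2) persists. By Lemma \ref{geometry}(a), whose proof is uniform under the perturbation, the new height function has no other critical point in a fixed neighbourhood. Its remaining critical points are close to the old ones, so (S1) persists as well.

Fix a smooth positive probability density on $M_0$. Let $\mathcal G_j$ be the set of embeddings whose regular points have measure greater than $1-1/j$. Such an embedding has a compact set of regular points of measure greater than $1-1/j$, and these points stay regular under small perturbations. So $\mathcal G_j$ is open. For any embedding $X$, we have shown that $P\circ X\in\bigcap_j\mathcal G_j$ for almost every $P$ near the identity. Thus $\bigcap_j\mathcal G_j$ is a dense $G_\delta$ set, and the conclusion holds on it. \qquad$\Box$

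\medskip
\noindent{\bf Proof of Corollary \ref{threshold}.}
At a curved point, the forms $n\cdot\II_x$ make up an $m$-dimensional space of symmetric matrices whose nonzero members are invertible. If $m>\rho(k/2)+1$, there is no such space by \cite{ALP}, and (1) follows from Theorem \ref{main}.

If $m\le\rho(k/2)+1$, such a space exists. Write a given submanifold locally as the graph of $F$ with $DF(0)=0$. Choose a homogeneous quadratic map $q$ such that the Hessians at $0$ of the components of $F+q$ form a basis of that space. Replace $F$ by $F+\chi(\cdot/\eta)q$, where $\chi\in C_c^\infty$ equals $1$ near $0$. This creates a curved point, and the change is $O(\eta)$ in $C^1$. Having a curved point is $C^2$-open, so (2) follows from Theorem \ref{no}. \qquad$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{jets}.}
The point $(0,z_0)$ is a fold whenever the polynomial
\[
Q_0=\partial_1^3F_1(0)\cdot\det H\cdot\partial_1^2F_2(0)
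\]
is nonzero. By implicit differentiation of \eqref{partner}, every Taylor coefficient of $s$ and $b$ is a polynomial in finitely many Taylor coefficients of $F$, divided by a power of \eqref{jac}. The same is then true of the minors in (S2). It therefore suffices to find one $F$ with $Q_0\ne0$ that satisfies (S2). We can then take $Q$ to be $Q_0$ times the numerator of a Taylor coefficient that is nonzero for this $F$.

Write $u=(p,q)\in\R\times\R^{k-1}$ and $g(p)=(p^2,\dots,p^k)$. Set
\[
F_1=\tfrac13p^3+\tfrac12|q|^2,\qquad F_2=-\tfrac12p^2-\epsilon\,q\cdot g(p),\qquad F_i=0\quad(i\ge3).
\]
Then $Q_0=-2$. For $z=(1,t,0,\dots,0)$, the point $(p',q')=\tau_z(p,q)$ depends smoothly on $(p,q,t,\epsilon)$ near $0$. Equality of the gradients in $q$ gives
\[
q'=q+\epsilon t\big(g(p')-g(p)\big).
\]
When $\epsilon=0$, equation \eqref{partner} gives $p'=t-p$.

Start at the origin and apply these maps with parameters $t_1,\dots,t_k$. If $p_0=0,p_1,\dots,p_k$ are the successive first coordinates, the endpoint is
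\[
\Big(p_k,\ \epsilon\sum_{i=1}^kt_i\big(g(p_i)-g(p_{i-1})\big)\Big).
\]
Its Jacobian in $(t_1,\dots,t_k)$ is $\epsilon^{k-1}J_\epsilon(t)$, where $J_\epsilon(t)$ is smooth in $(t,\epsilon)$. At $\epsilon=0$ we have $t_i=p_i+p_{i-1}$, so $p_1,\dots,p_k$ are linear coordinates. Differentiating in them gives $J_0=\pm\det(V_1,\dots,V_{k-1})$, where
\[
V_i=g(p_{i+1})-g(p_{i-1})-(p_{i+1}-p_{i-1})g'(p_i).
\]
For $k=1$ the empty determinant is $1$.

Let $1\le i\le k-1$, and suppose $p_1,\dots,p_i$ have been chosen so that $V_1,\dots,V_{i-1}$ are independent. Take a nonzero $\xi\in\R^{k-1}$ orthogonal to them. Then $\xi\cdot V_i$ is a polynomial of degree at least two in $p_{i+1}$, so some choice of $p_{i+1}$ makes $V_1,\dots,V_i$ independent. By induction, $J_0$ is a nonzero polynomial. One of its Taylor coefficients at $t=0$ is therefore nonzero, and the same coefficient of $J_\epsilon$ is nonzero for small $\epsilon$. Thus (S2) holds for all small $\epsilon\ne0$. \qquad$\Box$

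\begin{thebibliography}{CNSW}

\bibitem[ALP]{ALP} J.~F. Adams, P.~D. Lax and R.~S. Phillips, \emph{On matrices whose real linear combinations are nonsingular}, Proc. Amer. Math. Soc. 16 (1965), 318--322; correction, 17 (1966), 945--947.

\bibitem[Ar]{Ar} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

\bibitem[Bo]{Bo} M. Bownik, \emph{Selector form of Weaver's conjecture and frame sparsification}, arXiv:2405.18235.

\bibitem[CL]{CL} X. Chen and B. Liu, \emph{Fourier frames on smooth surfaces with nonvanishing Gaussian curvature}, arXiv:2507.05777.

\bibitem[CNSW]{CNSW} M. Christ, A. Nagel, E.~M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999), 489--577.

\bibitem[De]{De} J. Denson, \emph{The maximum codimension of a Salem submanifold}, arXiv:2606.25157.

\bibitem[DHW]{DHW} D.~E. Dutkay, D. Han and E. Weber, \emph{Continuous and discrete Fourier frames for fractal measures}, Trans. Amer. Math. Soc. 366 (2014), 1213--1235.

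\bibitem[FL]{FL} S. Fan and B. Liu, \emph{Lower bounds for parameter-dependent oscillatory integrals and Fourier frames on hypersurfaces}, arXiv:2610.04799.

\bibitem[FS]{FS} D. Freeman and D. Speegle, \emph{The discretization problem for continuous frames}, Adv. Math. 345 (2019), 784--813.

\bibitem[ILLW]{ILLW} A. Iosevich, C.-K. Lai, B. Liu and E. Wyman, \emph{Fourier frames for surface-carried measures}, Int. Math. Res. Not. IMRN (2022), no.~3, 1644--1665.

\bibitem[KL]{KL} M.~N. Kolountzakis and C.-K. Lai, \emph{Non-spectrality of some piecewise smooth curves and unions of line segments}, arXiv:2507.00581.

\bibitem[Lev]{Lev} N. Lev, \emph{Fourier frames for singular measures and pure type phenomena}, Proc. Amer. Math. Soc. 146 (2018), 2883--2896.

\end{thebibliography}

\end{document}
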